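\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\GL}{GL}
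\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{A half-plane criterion for Anosov holonomy of Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(\cE,\varphi)$ be a Higgs bundle of rank $n\geq 3$ with smooth spectral curve $\lambda^n=q$, and let $\rho_t$ be the holonomy of $(\cE,t\varphi)$. Suppose that the $k$-th power of the deck transformation preserves the spectral line bundle, and that its eigenvalues at the ramification points lie in an open half-plane. We prove that $\rho_t$ is then $k$-Anosov for all large $t\in\C$ outside finitely many exponentially thin cusps. Conversely, for very general $q$, if the condition fails even with a closed half-plane, then non-Anosov parameters go to infinity in every direction. In odd rank this is a necessary and sufficient criterion, for every simple root.

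We obtain unbounded families of Borel Anosov representations from cyclic Higgs bundles outside the Hitchin section in every odd rank. In rank three, over a very general cubic differential, the minimal Slodowy slice of Bronstein, Davalo and Li turns out to consist exactly of the Higgs bundles whose whole $\C^*$-orbit is Anosov.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed Riemann surface of genus $g\geq2$, with canonical bundle $\cK$. Non-Abelian Hodge theory \cite{Hit87,Sim88} attaches a representation of $\pi_1X$ to every stable Higgs bundle of degree zero. It does so through a nonlinear PDE, and the geometry of the representation is hard to read from the holomorphic data. Bronstein, Davalo and Li \cite[Question 1.1]{BDL26} ask for properties of a Higgs bundle that make its holonomy discrete and faithful. The robust form of discreteness is the Anosov property, and for it one can also ask for necessary conditions.

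\begin{que}\label{que}
Which Higgs bundles have Anosov holonomy, and for which simple roots?
\end{que}

We say that $\rho:\pi_1X\to\GL(n,\C)$ is \emph{$k$-Anosov} if the ratio $s_{k+1}/s_k$ of singular values of $\rho(\gamma)$ decays exponentially in the word length of $\gamma$ \cite{KLP17,BPS19}. It is \emph{Borel Anosov} if this holds for all $0<k<n$. Such representations are discrete and faithful.

The known answers to Question \ref{que} are sufficient conditions, and they come from two sources. The first is positivity in a real form, as for Hitchin and maximal representations \cite{Lab06,BILW05}. The second is a maximum principle for cyclic Higgs bundles of a particular shape. It was used in $\SO(2,3)$ by Filip \cite{Fil21} and Zhang \cite{Zha25}, and in $\SL(3,\R)$ by Bronstein and Davalo \cite{BD25}. Bronstein, Davalo and Li \cite{BDL26} then treated the restricted Slodowy slice of the minimal $\mathfrak{sl}_2$-triple in every type but $E_8$. In $\SL(n,\C)$ their slice is $1$-Anosov. Yao and Zhang \cite{YZ26} used the slice of \cite{BD25} to build non-Hitchin Borel Anosov representations in ranks divisible by three.

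Another line of work studies $(\cE,t\varphi)$ for large $t$. The harmonic metric decouples away from the branch points \cite{CL17,MS23}, and for cyclic bundles in the Hitchin section this gives the growth of the holonomy of a fixed curve; see \cite{LTW22,Ma26} for ranks three and four. In rank two, the spectral line bundle appears in the limit as a bending cocycle \cite{OSWW20}. The Anosov property is of a different nature, as it concerns all curves at a fixed $t$.

In this paper we study Question \ref{que} at large $t$, on the whole Hitchin fiber over a cyclic spectral curve. In odd rank, and for a very general such curve, we find a criterion that is both necessary and sufficient.

\subsection{The half-plane criterion}

Fix $n\geq3$ and $0<k<n$, and set $\zeta=e^{2\pi i/n}$. Let $q\in H^0(X,\cK^n)$ have simple zeros, forming a set $Z$. The spectral curve $\Sigma=\{\lambda^n=q\}\subset\cK$ is smooth. The projection $f:\Sigma\to X$ is a cyclic cover, with deck transformation $\sigma$ given by multiplication by $\zeta$. We identify $Z$ with the set of fixed points of $\sigma$.

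Fix a square root of $\cK$. By \cite{BNR89}, the Higgs bundles of degree zero with spectral curve $\Sigma$ are the bundles
\[
\cE=f_*\cL\otimes\cK^{(n-1)/2},\qquad \varphi=\text{multiplication by }\lambda,
\]
where $\cL$ is a line bundle of degree zero on $\Sigma$. They are stable, and $\cL=\mathcal O$ gives the Hitchin section. For $t\in\C^*$ let $\rho_t$ be the holonomy of $(\cE,t\varphi)$, and set
\[
B_k=\{t\in\C^*\mid \rho_t\text{ is not $k$-Anosov}\}.
\]
We write $\partial_\infty B_k\subset S^1$ for the closed set of limits of $t/|t|$ as $t\to\infty$ in $B_k$.

\begin{defn}
Give $\cL$ its flat unitary metric. Suppose that there is an isomorphism $\phi:(\sigma^k)^*\cL\to\cL$, and scale it to be unitary. At $z\in Z$ it acts on $\cL_z$ by a number $\phi_z\in S^1$. We call these numbers the \emph{$k$-phases} of $\cL$. They are well defined up to a common rotation.
\end{defn}

Throughout, half-planes are bounded by a line through $0\in\C$.

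\begin{mainthm}\label{A}
Suppose that $(\sigma^k)^*\cL\simeq\cL$ and that the $k$-phases lie in an open half-plane. Then there are a finite set $\Theta\subset S^1$ and constants $c,\tau_0>0$ such that $\rho_t$ is $k$-Anosov whenever
\[
|t|\geq\tau_0\qquad\text{and}\qquad\dist(t/|t|,\Theta)\geq e^{-c|t|}.
\]
In particular $B_k$ has finite area and $\partial_\infty B_k$ is finite.
\end{mainthm}

Theorem \ref{A} holds for every $q$ with simple zeros. The converse holds for \emph{generic} pairs $(X,q)$, in the sense of Definition \ref{def:generic}. This notion does not depend on $\cL$ or on $k$, and it excludes only countably many proper analytic subsets.

\begin{mainthm}\label{B}
Let $(X,q)$ be generic. If $\partial_\infty B_k\neq S^1$, then $(\sigma^k)^*\cL\simeq\cL$ and the $k$-phases lie in a closed half-plane.

If moreover $n/\gcd(n,k)$ is odd, for instance if $n$ is odd, the following are equivalent for every $\cL$:
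\begin{enumerate}
\item[(i)] $(\sigma^k)^*\cL\simeq\cL$ and the $k$-phases lie in an open half-plane;
\item[(ii)] $\partial_\infty B_k$ is finite;
\item[(iii)] $\rho_t$ is $k$-Anosov for all large $t$ in some open sector.
\end{enumerate}
\end{mainthm}

Thus a cyclic symmetry of the Higgs bundle, which is a hypothesis in \cite{Fil21,Zha25,BD25,BDL26}, is here a consequence of the Anosov property.

\subsection{Cyclic bundles and the minimal Slodowy slice}

A Higgs bundle is \emph{cyclic} if $\cE=\bigoplus_{j\in\Z/n}\cL_j$ is a sum of line bundles and $\varphi$ is a sum of arrows $\varphi_j:\cL_j\to\cL_{j+1}\cK$. For such bundles the criterion depends only on the set $J\subset\Z/n$ of indices for which $\varphi_j$ has a zero.

\begin{mainthm}\label{C}
Let $(\cE,\varphi)$ be cyclic of degree zero, and suppose that $q=\prod_j\varphi_j$ has simple zeros. If the points $\zeta^{jk}$, $j\in J$, lie in an open half-plane, then the conclusion of Theorem \ref{A} holds. If they do not, $n$ is odd and $(X,q)$ is generic, then $\partial_\infty B_k=S^1$.

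In particular, for all $t$ outside a set of finite area:
\begin{enumerate}
\item[(i)] $\rho_t$ is Borel Anosov if $n$ is odd and $|J|\leq2$;
\item[(ii)] $\rho_t$ is discrete and faithful if $4^{|J|-1}<n$.
\end{enumerate}
\end{mainthm}

The case $|J|=1$ is the Hitchin section, up to a twist. For $n=3$, the condition $|J|\leq2$ defines the restricted minimal Slodowy slice. In that rank the spectral curve is cyclic as soon as the harmonic map is conformal, and we obtain a converse to the main theorem of \cite{BDL26}.

\begin{mainthm}\label{D}
Let $n=3$, let $(X,q)$ be generic, and let $(\cE,\varphi)$ be any $\SL(3,\C)$-Higgs bundle with $\tr\varphi^2=0$ and $\det\varphi=q$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\rho_t$ is Anosov for all $t\in\C^*$;
\item[(ii)] $\rho_t$ is Anosov for all large $t$ in some open sector;
\item[(iii)] $(\cE,\varphi)$ lies in the restricted minimal Slodowy slice.
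\end{enumerate}
\end{mainthm}

\begin{rem}
Question \ref{que} is not settled in full. Unlike the results of \cite{BDL26}, Theorem \ref{A} says nothing about small $t$. We do not decide what happens inside the cusps. When $n/\gcd(n,k)$ is even, we leave open the borderline case of phases that lie in a closed half-plane but in no open one.
\end{rem}

\subsection{Techniques}

We follow the geodesics of the flat cone metric $|q|^{2/n}$. At large $t$, at most two lines of $\Lambda^k\cE$ matter at any point of a geodesic. We show that crossing a zero acts on them as the \emph{sum} of the two Abelian transports going around that zero (Proposition \ref{prop:passage}). This rule is in the spirit of the detour rule of Gaiotto, Moore and Neitzke \cite{GMN13} and of the unipotent factors of \cite{DW15,LTW22}. Our proof needs no local model. It uses only flatness and the estimates of Mochizuki and Szab\'o \cite{MS23} away from the zeros.

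The holonomy is then approximated by a continued fraction, whose coefficients have the arguments of the $\phi_z^{\pm1}$. The half-plane condition is the sector condition in Van Vleck's convergence theorem \cite{VV01}. As in \cite{BD25,BDL26}, we conclude with nested cones. Here the nesting has to beat an exponentially small error, and it does so unless the geodesic runs for a long time in a wide flat cylinder. There are finitely many such cylinders, and they account for the set $\Theta$.

For the converse we find closed geodesics for which the $k$-th and $(k+1)$-st eigenvalues have equal moduli. The equidistribution theorem of Eskin, Mirzakhani and Mohammadi \cite{EMM15} lets us copy them from one explicit flat surface onto any generic one, in any range of directions.

\subsection{Organization of the paper}

Section \ref{sec:setup} describes the Abelian limit. Section \ref{sec:analysis} computes parallel transport across a zero. Section \ref{sec:cones} constructs the nested cones and proves Theorem \ref{A}. Section \ref{sec:moduli} proves Theorems \ref{B}, \ref{C} and \ref{D}, using a flat surface built in Appendix \ref{app}.

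\section{Cyclic spectral curves}\label{sec:setup}

In this section we compute the phases of cyclic bundles, and we describe parallel transport away from the zeros.

\subsection{Phases and cyclic Higgs bundles}

\begin{lem}\label{lem:phases}
\begin{enumerate}
\item[(i)] The ratio of two $k$-phases is a root of unity whose order divides $n/\gcd(n,k)$.
\item[(ii)] The bundle $(\cE,\varphi)$ is cyclic if and only if $\sigma^*\cL\simeq\cL$. In this case, up to a common rotation, the $k$-phase at a zero of $\varphi_j$ is $\zeta^{jk}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=n/\gcd(n,k)$ be the order of $\sigma^k$. The composition of $m$ translates of $\phi$ is an automorphism of $\cL$, hence a constant. Its value at $z$ is $\phi_z^m$, which proves (i).

An isomorphism $\sigma^*\cL\simeq\cL$ can therefore be scaled to an action of $\Z/n$. The sections with $\sigma^*s=\zeta^js$ form a line subbundle $\cL_j\subset\cE$, and $\lambda$ maps $\cL_j$ to $\cL_{j+1}\cK$. Conversely, such a grading defines an action. Near $z\in Z$, choose a coordinate $u$ on $\Sigma$ with $\sigma^*u=\zeta u$, and a generator $l$ of $\cL$ with $\sigma^*l=\zeta^{j+1}l$ for some $j$. Then $l,ul,\dots,u^{n-1}l$ generate $\cL_{j+1},\cL_{j+2},\dots,\cL_j$. So the arrow that vanishes at $z$ is $\varphi_j$, and the $k$-phase is $\zeta^{(j+1)k}$.
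\end{proof}

\subsection{The decoupled connection}

Write $t=\tau e^{i\theta}$ with $\tau>0$. All estimates below are for $\tau\to\infty$ and are uniform in $\theta$. The letter $C$ denotes constants independent of $t$.

On $X\setminus Z$, give $\cK$ the flat metric for which $|q|=1$. Together with the flat metric of $\cL$, it defines a flat metric $h_\infty$ on $\cE|_{X\setminus Z}$ for which the eigenlines of $\varphi$ are orthogonal. Let $\nabla^\infty$ be its Chern connection. Let $h_\tau$ be the harmonic metric of $(\cE,t\varphi)$ with the same determinant as $h_\infty$. It does not depend on $\theta$.

\begin{thm}[Mochizuki--Szab\'o, {\cite[Theorem 1.7]{MS23}}]\label{thm:MS}
On each compact subset of $X\setminus Z$, the section $h_\infty^{-1}h_\tau-\mathrm{Id}$ and its first derivatives are $O(e^{-\epsilon\tau})$ for some $\epsilon>0$.
\end{thm}

The limit in \cite{MS23} is indeed our $h_\infty$. It is induced by a flat metric on $\cL\otimes f^*\cK^{(n-1)/2}$ over $\Sigma\setminus Z$, with a parabolic weight at each point of $Z$, and its determinant is smooth on $X$. As $f$ is totally ramified, this forces a local generator to have norm comparable to $|u|^{-(n-1)/2}$. The same holds for our metric, and two flat metrics with bounded ratio are proportional.

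The representation $\rho_t$ is the holonomy of $D_t=\nabla^{h_\tau}+t\varphi+\bar t\varphi^{*h_\tau}$. We compare it with $D_t^\infty=\nabla^\infty+t\varphi+\bar t\varphi^{*h_\infty}$. For a path $c$, let $T(c)$ and $T^\infty(c)$ be their parallel transports \emph{on $\Lambda^k\cE$}. Norms are taken with respect to $h_\infty$.

\subsection{States}

For $x\notin Z$, the space $\Lambda^k\cE_x$ is an orthogonal sum of lines indexed by the $k$-element subsets $I\subset f^{-1}(x)$. Along a tangent vector $v$, the connection $D^\infty_t$ expands the line $I$ at $\tau$ times the \emph{rate} $-2\Re\big(e^{i\theta}\sum_{p\in I}\lambda_p(v)\big)$. Let $F(v)$ be the largest rate, and put $F(c)=\int F(c')$. This is a polygonal Finsler metric of the kind studied in \cite{PS26}.

We call a point $p\in f^{-1}(x)$ a \emph{state}, and attach to it the line $\cN_p\subset\Lambda^k\cE_x$ indexed by $\{p,\sigma p,\dots,\sigma^{k-1}p\}$. These lines form a flat unitary bundle $\cN$ on $\Sigma\setminus Z$, and
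\begin{equation}\label{eq:ratio}
\cN\otimes\sigma^*\cN^{-1}\simeq\cL\otimes(\sigma^k)^*\cL^{-1}.
\end{equation}
The rate of $\cN_p$ is $\Re\mu_p(v)$, where
\[
\mu=-2e^{i\theta}(1+\zeta+\dots+\zeta^{k-1})\,\lambda .
\]
We measure lengths on $\Sigma$ and $X$ with the flat metric $|\mu|$, which does not depend on $\theta$. Its cone angles are $2\pi(n+1)$ on $\Sigma$ and $2\pi+2\pi/n$ on $X$. For a unit vector $v$, write $\mu_p(v)=e^{i\alpha_p}$ with $|\alpha_p|\leq\pi$. Fix $\eta=\pi/(10n)$.

\begin{defn}
The state $p$ is \emph{dominant} for $v$ if $-\pi/n\leq\alpha_p<\pi/n$. It is \emph{active} if $|\alpha_p|\leq\pi/n+\eta$.
\end{defn}

A set of $k$ vertices of a regular polygon whose sum maximizes a nonzero linear form consists of consecutive vertices. So $F(v)$ is the rate of the dominant state. By compactness, there is $\epsilon_*>0$ such that every line other than those of the active states has rate at most $F(v)-\epsilon_*$.

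There are one or two active states. If there are two, they are $p_-$ and $p_+=\sigma p_-$, with $\alpha_{p_\pm}=\vartheta\pm\pi/n$ and $|\vartheta|\leq\eta$. We call $\vartheta$ the \emph{slope} of $v$. The state $p_-$ is dominant if and only if $\vartheta\geq0$, and its rate exceeds that of $p_+$ by $2\sin(\pi/n)\sin\vartheta$.

\begin{lem}\label{lem:free}
For each $d>0$ there is $\epsilon(d)>0$ such that, uniformly over paths $c$ of bounded length at distance at least $d$ from $Z$,
\[
T(c)=T^\infty(c)+O\big(e^{\tau(F(c)-\epsilon(d))}\big).
\]
\end{lem}

\begin{proof}
By Theorem \ref{thm:MS}, $D_t-D_t^\infty$ is exponentially small along $c$. Every subpath $b$ satisfies $\|T^\infty(b)\|\leq e^{\tau F(b)}$. The estimate follows from Duhamel's formula and Gr\"onwall's lemma.
\end{proof}

\section{Analysis near the zeros}\label{sec:analysis}

In this section we reduce the parallel transport along any geodesic of $X$ to a product of $2\times2$ matrices, with an exponentially small error in each factor.

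\subsection{Crossing a zero}

Choose $R>0$ such that the balls $B(z,3R)$, $z\in Z$, are disjoint embedded cones, and put $r=\frac12R\sin(\pi/n)$. Let $0<\delta<r\sin\eta$. A \emph{passage} at $z$ is a geodesic segment $c\subset\overline{B(z,r)}$ which meets $B(z,\delta)$ and whose endpoints $x,x'$ lie on the boundary circle. It is a straight chord or a union of two radii. At its endpoints it makes an angle at most $\eta$ with the radius.

Let $c_1$ and $c_2$ be the clockwise and counterclockwise arcs of that circle from $x$ to $x'$. Their angles lie between $\pi-2\eta$ and $\pi+2\pi/n+2\eta$. Let $P$ and $P'$ be the orthogonal projections onto the span of the lines of the active states at $x$ and at $x'$.

\begin{prop}\label{prop:passage}
If $\delta$ is small enough, there is $\epsilon>0$ such that every passage satisfies
\[
T(c)=P'\big(T^\infty(c_1)+T^\infty(c_2)\big)P+O\big(e^{\tau(F(c)-\epsilon)}\big).
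\]
\end{prop}

\begin{proof}
Let $\epsilon_0$ be the minimum of $\epsilon(r/2)$, $\epsilon_*r/4$ and $r\sin(\pi/n)$. It does not depend on $\delta$. Call a term \emph{negligible} if it is $O(e^{\tau(F(c)+5\delta-\epsilon_0)})$. We prove the formula up to negligible terms, and then take $5\delta<\epsilon_0$.

Let $b$ be a subsegment of $c$ with endpoints outside $B(z,\delta)$. Since $D_t$ is flat across $z$, we can replace $b\cap B(z,\delta)$ by an arc of $\partial B(z,\delta)$ of length at most $5\delta$. Lemma \ref{lem:free} gives
\begin{equation}\label{eq:rough}
\|T(b)\|\leq Ce^{\tau(F(b)+5\delta)} .
\end{equation}
Apply Lemma \ref{lem:free} to the initial or final piece of $c$ of length $r/4$, and \eqref{eq:rough} to the rest. We find that $T(c)(1-P)$ and $(1-P')T(c)$ are negligible. It remains to compute the coefficient of $T(c)$ from an active state $p$ over $x$ to an active state $p'$ over $x'$.

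\smallskip
\emph{Two flat sections.} Near $z$ on $\Sigma$, write $\xi=\int_z\mu=|\xi|e^{i\psi}$ with $\psi\in\R/2\pi(n+1)\Z$. The map $f$ reduces $\psi$ modulo $2\pi+2\pi/n$. Since $p$ and $p'$ are active, we can shift $\psi$ by a multiple of $2\pi$ so that
\begin{equation}\label{eq:prongs}
|\psi(p)-\pi|\leq\frac{6\pi}{5n},\qquad|\psi(p')-2\pi j|\leq\frac{6\pi}{5n}
\end{equation}
for some $0\leq j\leq n$. The sectors $S=\{|\psi-\pi|\leq\pi/2\}$ and $S'=\{|\psi-2\pi j|\leq\pi/2\}$ contain $p$ and $p'$, and each projects injectively to $X$. Let $\mathbf e$ and $\mathbf e'$ be unit $\nabla^\infty$-parallel sections of $\cN$ on $S$ and $S'$. We view them as sections of $\Lambda^k\cE$ on $f(S)$ and $f(S')$.

Let $w$ be the $D_t$-flat section of $\Lambda^k\cE$ on $B(z,3R)$ that equals $e^{-\tau R}\mathbf e$ at the point $\xi=-R$ of $S$. Consider the segment from this point to a point of $S\cap\{|\xi|=r\}$. It stays at distance at least $r/2$ from $z$. Its direction has argument at most $\arcsin(r/R)<\pi/n$ in absolute value, so $F=\Re\mu$ along it. By Lemma \ref{lem:free},
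\[
w=e^{\tau\Re\xi}\big(\mathbf e+O(e^{-\epsilon_0\tau})\big)\quad\text{on }S\cap\{|\xi|=r\}.
\]
Similarly, let $w^*$ be the flat section of the dual bundle that equals $e^{-\tau R}\langle\,\cdot\,,\mathbf e'\rangle$ at the point $\xi=R$ of $S'$. Using the segments that end at this point, we get
\[
w^*=e^{-\tau\Re\xi}\big(\langle\,\cdot\,,\mathbf e'\rangle+O(e^{-\epsilon_0\tau})\big)\quad\text{on }S'\cap\{|\xi|=r\}.
\]
The function $w^*(w)$ is constant. By \eqref{eq:rough}, up to a negligible term,
\begin{equation}\label{eq:coef}
\langle T(c)\mathbf e(p),\mathbf e'(p')\rangle=e^{\tau\Re(\xi(p')-\xi(p))}\,w^*(w).
\end{equation}
Moreover $\Re(\xi(p')-\xi(p))\leq F([x,z])+F([z,x'])\leq F(c)+2\delta$, by the triangle inequality at the midpoint of $c$. So it suffices to know $w^*(w)$ up to $O(e^{-\epsilon_0\tau})$.

\smallskip
\emph{The case $2\leq j\leq n$.} Modulo $2\pi+2\pi/n$ we have $2\pi j-\pi\equiv\pi-2\pi(j-1)/n$. Hence the central rays of $f(S)$ and $f(S')$ make an angle at most $\pi-2\pi/n$. At the point of the circle of radius $r$ halfway between them, both $w$ and $w^*$ are $O(e^{-\tau r\sin(\pi/n)})$. So \eqref{eq:coef} is negligible.

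\smallskip
\emph{The case $j\in\{0,1\}$.} Now $S$ and $S'$ share a boundary ray. Choose $\mathbf e'=\mathbf e$ on it. Evaluating there gives $w^*(w)=1+O(e^{-\epsilon_0\tau})$. Up to a negligible term, \eqref{eq:coef} is therefore the coefficient of $T^\infty$ along the arc from $p$ to $p'$ in $S\cup S'$.

\smallskip
Finally, $j=0$ holds exactly when the lift of $c_1$ starting at $p$ ends at $p'$. Indeed, if $j=0$ then $0<\psi(p)-\psi(p')<2\pi$ by \eqref{eq:prongs}, so the arc above projects to $c_1$. Conversely, the lift of $c_1$ ends at a point with $|\psi|\leq 17\pi/(5n)$. If that point is $p'$, then $j=0$ because $23\pi/(5n)<2\pi$. In the same way, $j=1$ corresponds to $c_2$.
\end{proof}

We fix such a $\delta$. Along a geodesic of $X$, consecutive passages are separated by a length at least $r$. We cut what lies between them into \emph{free segments}, of lengths in $[r,2r]$. Free segments stay at distance at least $\delta$ from $Z$. A \emph{step} is a passage or a free segment. Every geodesic segment is a concatenation of steps, apart from two end pieces of length at most $3r$.

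The \emph{reduced matrix} of a step is
\[
M(c)=e^{-\tau F(c)}P'\big(T^\infty(c_1)+T^\infty(c_2)\big)P
\]
for a passage, and $M(c)=e^{-\tau F(c)}P'T^\infty(c)P$ for a free segment. After decreasing $\epsilon$, every step satisfies
\begin{equation}\label{eq:step}
e^{-\tau F(c)}T(c)=M(c)+O(e^{-\epsilon\tau}).
\end{equation}

\subsection{The reduced matrices}

Assume now that $(\sigma^k)^*\cL\simeq\cL$. A holomorphic isomorphism of flat unitary line bundles is parallel. By \eqref{eq:ratio}, $\phi$ therefore induces a parallel unitary isomorphism $\Phi:\cN_{\sigma p}\to\cN_p$.

A small counterclockwise loop around $z$ in $X$ lifts to an arc from $p$ to $\sigma p$. Transport by $\nabla^\infty$ along this arc, followed by $\Phi$, is multiplication by $\phi_z$ times the monodromy of $\cK^{k(n-1)/2}$ around $z$. This monodromy is the same at all zeros. We rescale $\Phi$ so that the composition is exactly $\phi_z$.

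At an endpoint of a step with two active states, we use a unit vector $\mathbf e_-\in\cN_{p_-}$ and $\mathbf e_+=\Phi^{-1}\mathbf e_-$ as a basis. To a straight segment of length $\ell$ and slope $\vartheta$ we attach the matrix
\[
\Delta=e^{-|u|}\diag(e^u,e^{-u}),\qquad u=\tau\ell\sin(\pi/n)\sin\vartheta .
\]

\begin{lem}\label{lem:matrices}
Up to a scalar of modulus one, the reduced matrices are as follows.
\begin{enumerate}
\item[(i)] For a free segment with two active states, $M(c)=\Delta$.
\item[(ii)] Let $c$ be a passage at distance $d\geq0$ from $z$, with two active states at each end. Let $\vartheta,\vartheta'$ be the slopes of its two halves, and $\Delta,\Delta'$ their matrices. Put $a=\exp(-2\tau d\sin(\pi/n)\cos\vartheta)$. Then $c$ has one of two types:
\[
\text{right:}\ \ M(c)=\Delta'\begin{pmatrix}1&0\\ a\phi_z&1\end{pmatrix}\Delta,
\qquad
\text{left:}\ \ M(c)=\Delta'\begin{pmatrix}1&a\bar\phi_z\\0&1\end{pmatrix}\Delta .
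\]
If $d>0$, then $\vartheta=\vartheta'$ and the type is the side of $c$ on which $z$ lies. If $d=0$ and the type is right, then $\vartheta\geq\vartheta'$ and the angle at $z$ on the left of $c$ is $\pi+\vartheta-\vartheta'$. If $d=0$ and the type is left, then $\vartheta\leq\vartheta'$ and the angle on the right is $\pi+\vartheta'-\vartheta$.
\item[(iii)] If an end of the step has only one active state, the coefficient between the dominant states is $1$. The other coefficient, if there is one, lies in $[0,1]\cdot\{1,\phi_z,\bar\phi_z\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The claims on free segments hold because $\Phi$ is parallel. Let $c$ be a passage. Index the states $\sigma^ip$ over $x$ by integers $i$, with vectors $\mathbf e_i=\Phi^{-i}\mathbf e_0$ and real angles $\alpha_i=\alpha_0+2\pi i/n$. Let $\mathbf e_i'$ be the $\nabla^\infty$-transport of $\mathbf e_i$ along $c_1$. By the normalization of $\Phi$,
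\begin{equation}\label{eq:rule}
T^\infty(c_1)\mathbf e_i\in\R_{>0}\,\mathbf e'_i,\qquad T^\infty(c_2)\mathbf e_i\in\R_{>0}\,\phi_z\mathbf e'_{i+1}.
\end{equation}
The outgoing angles are $\alpha_i'=\alpha_i-\omega$ for some $\omega\in[0,2\pi/n]$. Here $\omega=0$ for a chord with $z$ on its right, and $\omega=2\pi/n$ for a chord with $z$ on its left. If $c$ contains $z$, its angles there are $\pi+\omega$ on the left and $\pi+2\pi/n-\omega$ on the right.

If $i$ is dominant at $x$, then $i$ or $i+1$ is dominant at $x'$. The corresponding coefficient in \eqref{eq:rule} has modulus $e^{\tau F(c)}$. If $c$ contains $z$, no coefficient is larger. If it does not, the two ends have the same number of active states. This proves (iii).

In case (ii), let $0$ and $1$ be the active indices at $x$. If $\omega\leq2\eta$, the active indices at $x'$ are $0$ and $1$, and $\vartheta'=\vartheta-\omega$. Otherwise $\omega\geq2\pi/n-2\eta$, they are $1$ and $2$, and $\vartheta'=\vartheta+2\pi/n-\omega$. By \eqref{eq:rule} we obtain the two triangular shapes, after dividing by $\phi_z$ in the second case.

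To find the moduli, let $m$ be the midpoint of $c$ and integrate $\Re\mu$ along $x\to m\to z\to m\to x'$. The outer pieces give $\Delta$ and $\Delta'$. The inner pieces cancel for a diagonal coefficient. For the off-diagonal one they contribute $-d\big(\sin(\vartheta+\pi/n)-\sin(\vartheta-\pi/n)\big)$, which gives $a$.
\end{proof}

\section{Nestedness and regularity}\label{sec:cones}

In this section the $k$-phases lie in an open half-plane. We rotate $\phi$ so that $|\arg\phi_z|\leq\psi_0<\pi/2$ for all $z$, and we put
\[
\cS=\{se^{i\psi}\mid0\leq s\leq1,\ |\psi|\leq\psi_0\},\qquad
\kappa=\min(1,\delta/2,\epsilon/23),\qquad\nu=e^{-2\kappa\tau}.
\]
For large $\tau$, the error in \eqref{eq:step} is at most $\nu^{11}$.

\subsection{Nestedness of cones}

Let $N=\binom nk$. At each endpoint of a step, complete the basis of the active lines to a unitary basis of $\Lambda^k\cE$, \emph{with the dominant state first} and the other active state, if any, second. Then $M(c)$ occupies the upper left $2\times2$ block. Consider the matrices
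\[
\mathsf D(\gamma)=\begin{pmatrix}1&0\\0&\gamma\end{pmatrix},\quad
\mathsf L(\beta)=\begin{pmatrix}1&0\\\beta&1\end{pmatrix},\quad
\mathsf U(\beta)=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\quad
\mathsf W(\beta)=\begin{pmatrix}\beta&1\\1&0\end{pmatrix},
\]
where $\gamma\in[0,1]$ and $\beta\in\cS$, with $|\beta|=1$ in the case of $\mathsf W$.

By Lemma \ref{lem:matrices}, the block is a product of at most three of these matrices, of which at most one is not diagonal. In case (iii) it is $\mathsf D(0)\mathsf U(\beta)$ or $\mathsf L(\beta)\mathsf D(0)$. In case (ii), the middle factor is $\mathsf W$ exactly when the dominant state changes from $p_\mp$ to $p_\pm$. Indeed such a change requires $d=0$, and it goes from $p_-$ to $p_+$ for the right type and from $p_+$ to $p_-$ for the left type.

We call a step \emph{$\mathsf L$-strong} if its factors include a $\mathsf D(\gamma)$ with $\gamma\leq1-\nu$, or a $\mathsf W$, or an $\mathsf L(\beta)$ with $|\beta|\geq\nu$. We define \emph{$\mathsf U$-strong} steps in the same way, with $\mathsf U$ in place of $\mathsf L$.

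Let $\DD[x,y]\subset\C$ be the closed disk with diameter $[x,y]\subset\R$. Our cones are
\[
\cC(a,b)=\big\{[1:w:w']\ \big|\ w\in\DD[-a\nu^2,b\nu^{-2}],\ w'\in\C^{N-2},\ |w'|\leq1\big\}\subset\C\mathbb P^{N-1}.
\]
We measure distances in the affine chart $(w,w')$.

\begin{prop}\label{prop:nest}
There is a constant $C_1$ such that the following holds for large $\tau$ and $a,b\in[1/2,1]$. For every step $c$, the map $T(c)$ sends $\cC(a,b)$ into $\cC(a'+C_1\nu^2,b'+C_1\nu^2)$, at distance at least $\nu^4$ from its boundary. Here $a'=1-\nu$ if $c$ is $\mathsf L$-strong and $a'=a$ otherwise. Likewise $b'=1-\nu$ if $c$ is $\mathsf U$-strong and $b'=b$ otherwise.
\end{prop}

\begin{proof}
The unit vectors of $\cS$ lie in a disk $\DD[c_0,C_0]$ with $c_0>0$. Hence $\beta\in\DD[c_0|\beta|,C_0|\beta|]$ for all $\beta\in\cS$. Let $w\in\DD[-x,y]$, where $x$ and $1/y$ are comparable to $\nu^2$. The four matrices act on $w$ as follows.
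\begin{itemize}
\item[-] $\mathsf D(\gamma)$ sends $w$ into $\DD[-\gamma x,\gamma y]$.
\item[-] $\mathsf L(\beta)$ sends $w$ to $w+\beta\in\DD[-x+c_0|\beta|,\,y+C_0]$.
\item[-] $\mathsf U(\beta)$ adds $\beta$ to $1/w$, which lies outside the open disk with diameter $(-1/x,1/y)$. So the image lies in $\DD[-x_1,y_1]$, where $1/x_1=1/x-C_0$ and $1/y_1=1/y+c_0|\beta|$.
\item[-] $\mathsf W(\beta)$ sends $w$ to $1/(\beta+w)\in\DD[0,2/c_0]$.
\end{itemize}
Thus each factor increases $a$ and $b$ by at most $C\nu^2$. After a factor that makes the step $\mathsf L$-strong, the first parameter can be taken to be $1-\nu+C\nu^2$. The same holds for $\mathsf U$-strong steps and the second parameter.

We now add the error. Let $(1,w,w')$ represent a point of $\cC(a,b)$. The first coordinate of its image under $M(c)$ has modulus at least $\nu^2/C$. This needs checking only for $\mathsf U$, where the vector $(1+\beta w,w)$ has norm at least $1/2$ and its second coordinate is at most $C\nu^{-2}$ times its first. The error in \eqref{eq:step} changes the image vector by $O(\nu^9)$. It therefore moves the image point by $O(\nu^5)$. Increasing both parameters by a further $2\nu^2$ absorbs this and leaves the required margin.
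\end{proof}

\subsection{Long strips}

It remains to see that strong steps occur often enough. We regard $(\Sigma,\lambda)$ as a translation surface.

\begin{lem}\label{lem:strip}
For every $0<h\leq1$ there are a finite set of directions on $\Sigma$ and a constant $C$ with the following property. If a rectangle of width $h$ and length $\ell\geq C$ is isometrically immersed in $\Sigma\setminus Z$, its long side makes an angle at most $C/\ell$ with one of these directions.
\end{lem}

\begin{proof}
Let $c:[0,\ell]\to\Sigma$ be the central line. By compactness of $\Sigma$, there are integers $1\leq s_1<s_2\leq\ell_0$ with $c(s_1)$ and $c(s_2)$ at distance less than $h/10$, where $\ell_0$ depends only on $h$. Hence a straight segment in the rectangle, starting at $c(s_1)$, maps to a closed geodesic. Its length $\ell_1$ is at most $\ell_0+1$, and its angle $\alpha$ with $c$ satisfies $\ell_1|\sin\alpha|\leq h/10$. Such closed geodesics lie in finitely many maximal cylinders.

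Suppose that $c$ reaches the boundary of this cylinder at a time in $[s_1,\ell-\ell_1]$. Following the boundary forward, we meet a zero within length $\ell_1$ without leaving the rectangle, which is impossible. So $(\ell-2\ell_0-1)|\sin\alpha|$ is at most the height of the cylinder.
\end{proof}

\begin{prop}\label{prop:often}
There is a finite set $\Theta\subset S^1$ such that the following holds when $\tau$ is large and $\dist(e^{i\theta},\Theta)\geq e^{-\kappa\tau/2}$. Any $\lceil\nu^{-1/2}\rceil$ consecutive steps of a geodesic include an $\mathsf L$-strong step and a $\mathsf U$-strong step.
\end{prop}

\begin{proof}
Let $c$ be a run of $\lceil\nu^{-1/2}\rceil$ steps in which one of the two kinds is missing. There is no factor $\mathsf D(0)$, so all endpoints have two active states. Every straight piece has length at least $r/2$ and $\gamma>1-\nu$, so all slopes are $O(\nu)$. There is no factor $\mathsf W$, so the dominant state is always $p_-$ or always $p_+$. Hence all passages of one type give factors $\mathsf L$, and all passages of the other type give factors $\mathsf U$.

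A passage with $d\leq\kappa$ has $a\geq\nu$ in Lemma \ref{lem:matrices}. So for one of the two types, say the right one, there is no passage with $d\leq\kappa$. Then no perpendicular of length at most $\kappa$, drawn to the right from a regular point of $c$, ends at a zero. At each zero on $c$, the angle on the right is $\pi+O(\nu)$. Thus $c$ has an immersed collar of width $\kappa$ on its right, with no zero in its interior.

Lift this collar to $\Sigma$ through the state $p_-$, and develop it with $\mu$. The path $c$ becomes a polygonal line whose directions all have argument $-\pi/n+O(\nu)$. Its length is comparable to $\nu^{-1/2}$, so it stays within $O(\nu^{1/2})$ of a line of argument $-\pi/n$. The collar therefore contains a rectangle in that direction, of width $\kappa/2$ and length at least $\nu^{-1/2}/C$. On $(\Sigma,\lambda)$, the argument of this direction is a constant minus $\theta$. By Lemma \ref{lem:strip}, $e^{i\theta}$ is within $C\nu^{1/2}=Ce^{-\kappa\tau}$ of a fixed finite set.
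\end{proof}

\subsection{Proof of the Anosov property}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $t$ as in Proposition \ref{prop:often}, with $\tau$ large. From now on, constants may depend on $t$. Let $c$ be a geodesic made of $m$ steps, with transports $A_1,\dots,A_m$.

Start from $a_0=b_0=1-\nu$, and define $a_i,b_i$ recursively by Proposition \ref{prop:nest}. By Proposition \ref{prop:often}, these numbers stay between $1-\nu$ and $1-\nu+C_1\nu^2\lceil\nu^{-1/2}\rceil\leq1$. So $A_i$ maps $\cC_{i-1}=\cC(a_{i-1},b_{i-1})$ into $\cC_i=\cC(a_i,b_i)$, at distance at least $\nu^4$ from the boundary. Each $\cC_i$ has diameter at most $3\nu^{-2}$.

We use the argument of Earle and Hamilton \cite{EH70}. For $x$ in the interior of $\cC_{i-1}$, the holomorphic map
\[
y\longmapsto A_i(y)+\tfrac14\nu^6\big(A_i(y)-A_i(x)\big)
\]
still takes values in the interior of $\cC_i$. Hence $A_i$ contracts the Carath\'eodory metrics of the interiors by the factor $(1+\nu^6/4)^{-1}$. It follows that the derivative of $T(c)=A_m\cdots A_1$ at $[1:1:0]$ is $O((1+\nu^6/4)^{-m})$. This holds in the affine chart, and so also in the Fubini--Study metric.

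For $A\in\GL(N,\C)$ and a unit vector $x$, the derivative of $A$ at $[x]$ has norm $\|\bar A\|/|Ax|$, where $\bar A:\C^N/x\to\C^N/Ax$ is the induced map. This is at least $s_2(A)/s_1(A)$. So $s_2/s_1$ of $T(c)$ decays exponentially in $m$.

Finally, represent $\gamma\in\pi_1X$ by a geodesic loop at a fixed base point. Its two end pieces have bounded transport for a smooth metric on $\cE$, and such a metric is comparable to $h_\infty$ at the endpoints of steps. The number of steps is at least $|\gamma|/C-C$. Since $s_2/s_1$ of $\Lambda^k\rho_t(\gamma)$ equals $s_{k+1}/s_k$ of $\rho_t(\gamma)$, the representation $\rho_t$ is $k$-Anosov.
\end{proof}

\section{Obstructions over generic differentials}\label{sec:moduli}

In this section we let $(X,q)$ vary, in order to find closed geodesics that obstruct the Anosov property. A closed geodesic is \emph{regular} if it avoids the zeros.

\subsection{Generic differentials}

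Let $\cQ$ be the connected complex manifold of pairs $(X,q)$, where $X$ is in Teichm\"uller space and $q$ has simple zeros. Let $\widehat\cQ\to\cQ$ be the finite cover on which the zeros are numbered. It is connected, because $\cK^n$ is very ample and the monodromy on a hyperplane section is the full symmetric group \cite[Chapter III, \S1]{ACGH85}.

The translation surface $(\Sigma,\lambda)$ defines a holomorphic map from $\widehat\cQ$ to a stratum of Abelian differentials with numbered zeros. The group $\GL^+(2,\R)$ acts on this stratum. Let $g_T=\diag(e^T,e^{-T})$, and let $r_\omega$ be the rotation by $\omega$. We use the following results, which hold whether or not the zeros are numbered.

\begin{thm}[{\cite[Theorems 2.1, 2.2, 2.6 and Proposition 2.16]{EMM15}}]\label{thm:EMM}
\ 
\begin{enumerate}
\item[(i)] Every closed $\GL^+(2,\R)$-invariant subset of a stratum is a finite union of affine invariant submanifolds. These are closed analytic subsets, and there are countably many of them.
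\item[(ii)] Let $Y$ lie in the orbit closure of $Y_0$ and have the same area. For every open interval $I$ there are $T_j\to\infty$ and $\omega_j\in I$ with $g_{T_j}r_{\omega_j}Y_0\to Y$.
\end{enumerate}
\end{thm}

\begin{defn}\label{def:generic}
The pair $(X,q)$ is \emph{generic} if, for a numbering of its zeros, the orbit closure of $(\Sigma,\lambda)$ contains the image of $\widehat\cQ$.
\end{defn}

By Theorem \ref{thm:EMM}(i), the pairs that are not generic lie in countably many proper closed analytic subsets of $\cQ$.

\subsection{Closed geodesics and homology}

\begin{prop}\label{prop:generate}
Let $(X,q)$ be generic, and let $I$ be an open arc of directions. The regular closed geodesics of $\Sigma$ with direction in $I$ generate $H_1(\Sigma,\Z)$.
\end{prop}

\begin{proof}
We forget the numbering of the zeros. Let $\mathcal M$ be the orbit closure of $\Sigma$. For $Y\in\mathcal M$, let $\Gamma(Y)\subset H_1(Y,\Z)$ be the subgroup generated by all regular closed geodesics. Finitely many of them generate it, and they persist under small deformations. So $\Gamma(Y)\subset\Gamma(Y')$ for $Y'$ near $Y$.

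\smallskip
\emph{Step 1: $\Gamma(\Sigma)$ extends to a local system on $\cQ$.} Let $A=H_1(\Sigma,\Z)/\Gamma(\Sigma)$. Since the orbit of $\Sigma$ is dense, $A$ is a quotient of $H_1(Y,\Z)/\Gamma(Y)$ for every $Y\in\mathcal M$. Let $O\subset\mathcal M$ be the invariant set on which these two groups are isomorphic. For $Y\in O$ and $Y'$ near $Y$ we have surjections
\[
A\simeq H_1(Y,\Z)/\Gamma(Y)\to H_1(Y',\Z)/\Gamma(Y')\to A .
\]
A surjective endomorphism of a finitely generated Abelian group is injective. Hence $O$ is open and $\Gamma$ is locally constant on $O$.

By Theorem \ref{thm:EMM}(i), the preimage of $\mathcal M\setminus O$ in $\cQ$ is a proper analytic subset. Its complement is connected and dense, and its fundamental group surjects onto that of $\cQ$. So $\Gamma(\Sigma)$ extends to a local system of subgroups $\overline\Gamma$ on $\cQ$. By persistence, $\overline\Gamma$ contains all regular closed geodesics at \emph{every} point of $\cQ$.

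\smallskip
\emph{Step 2: $\overline\Gamma$ contains the vanishing cycles.} Take the surface of Lemma \ref{lem:model} with $d_1<d_2,d_3$, and perturb it to a point of $\cQ$. The geodesic $c$ lies in a cylinder whose two boundary loops each pass once through a single zero, $z_0$ and $z_1$ respectively. Shrink and twist this cylinder until $z_0$ and $z_1$ collide. The limit $(X_*,q_*)$ has one double zero, where the spectral curve has the singularity $y^n=x^2$.

Let $G$ be the Milnor fiber in a nearby spectral curve. It is the preimage of a disk containing $z_0$ and $z_1$. The curve $c$ passes once between these points, so its $n$ closed lifts cut $G$ into two disks. Their classes therefore generate $H_1(G,\partial G;\Z)$. The variation map $H_1(G,\partial G;\Z)\to H_1(G,\Z)$ of the local monodromy is an isomorphism \cite[Chapter 2]{AGV88}. Since $\overline\Gamma$ contains the lifts and is invariant under monodromy, it contains the image of $H_1(G,\Z)$. The discriminant in $H^0(X_*,\cK^n)$ is irreducible, being the cone over a dual variety. So $\overline\Gamma$ contains all the vanishing cycles of the family of spectral curves over $X_*$.

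\smallskip
\emph{Step 3: $\overline\Gamma$ is everything.} Let $\chi$ be a unitary character of the first homology of a smooth spectral curve over $X_*$, trivial on $\overline\Gamma$. Let $V\subset H^0(X_*,\cK^n)$ be the set of differentials whose zeros are simple except for at most one double zero. Its complement has codimension at least two, so $V$ is $2$-connected.

The total space of the family of spectral curves over $H^0(X_*,\cK^n)$ is an affine bundle over the total space of $\cK$. It is thus smooth and homotopy equivalent to $X_*$. Its restriction $\Pi:\mathcal Y\to V$ is the complement of a subset of codimension at least two, so $\pi_1\mathcal Y=\pi_1X_*$. As $\chi$ kills the vanishing cycles, it defines a global section of $R^1\Pi_*\mathrm U(1)$. Since $H^2(V,\mathrm U(1))=0$, the Leray spectral sequence shows that $\chi$ comes from $\mathcal Y$. So it is the pullback of a character $\chi_0$ of $H_1(X_*,\Z)$.

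The curve $c$ of Step 2 is non-separating. Changing the marking, we see that every primitive class of $H_1(X_*,\Z)$ is the projection of a regular closed geodesic at some point of $\cQ$. Hence $\chi_0$ is trivial. This proves that $\Gamma(\Sigma)=H_1(\Sigma,\Z)$.

\smallskip
\emph{Step 4: directions.} Choose finitely many regular closed geodesics that generate $H_1(\Sigma,\Z)$. Let $Y$ be a rotated copy of $\Sigma$ on which none of them is horizontal. Apply Theorem \ref{thm:EMM}(ii) with rotations $r_{\omega_j}$ that make vertical some direction in a compact subarc of $I$. For large $j$, the geodesics persist on $g_{T_j}r_{\omega_j}\Sigma$ and generate its homology. On $r_{\omega_j}\Sigma$ their directions tend to the vertical. Suitably oriented, they therefore have directions in $I$ on $\Sigma$.
\end{proof}

\subsection{Eigenvalue crossings}

\begin{lem}\label{lem:cross}
Let $M(u)\in\SL(2,\C)$, $|u|\leq u_0$, be a continuous family with distinct eigenvalues $m(u)^{\pm1}$, where $m$ is continuous. Suppose that $\log|m|$ has opposite signs at $\pm u_0$. Then there is $\epsilon_1>0$ with the following property.

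Let $t(u)$ be a path in $\C^*$ and let $\gamma\in\pi_1X$ be nontrivial. Suppose that, after multiplication by a continuous nonzero scalar function of $u$, each $\Lambda^k\rho_{t(u)}(\gamma)$ is conjugate to a matrix within $\epsilon_1$ of $M(u)\oplus0$. Then the path meets $B_k$.
\end{lem}

\begin{proof}
For small $\epsilon_1$, the two eigenvalues of largest modulus are simple, close to $m(u)$ and $m(u)^{-1}$, and continuous in $u$. So their moduli agree for some $u$. For a $k$-Anosov representation $\rho$, applying the definition to the powers of $\gamma$ shows that $\Lambda^k\rho(\gamma)$ has a single eigenvalue of largest modulus.
\end{proof}

Let $c$ be an oriented regular closed geodesic of $\Sigma$, of length $\ell$. Its projection to $X$ is a closed geodesic of a locally $\mathrm{CAT}(0)$ metric, so it represents a nontrivial element $\gamma$. There is exactly one phase $e^{i\theta_c}$ for which $\arg\mu=-\pi/n$ along $c$. For $\theta=\theta_c+\vartheta$ with $\vartheta$ small, the projection has slope $\vartheta$ and $c$ follows the state $p_-$. At a fixed large $\tau$ we use
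\begin{equation}\label{eq:u}
u=\tau\ell\sin(\pi/n)\sin\vartheta
\end{equation}
as a parameter on the arc $t=\tau e^{i(\theta_c+\vartheta)}$.

\begin{prop}\label{prop:noninv}
If $(X,q)$ is generic and $(\sigma^k)^*\cL\not\simeq\cL$, then $\partial_\infty B_k=S^1$.
\end{prop}

\begin{proof}
The holonomy $\chi$ of the flat bundle \eqref{eq:ratio} is a nontrivial character of $H_1(\Sigma,\Z)$. By Proposition \ref{prop:generate}, the phases $e^{i\theta_c}$ of the geodesics with $\chi(c)\neq1$ are dense in $S^1$. Fix such a $c$. By Lemma \ref{lem:free}, for $|u|\leq1$ and $\tau\to\infty$, a scalar multiple of $\Lambda^k\rho_t(\gamma)$ is conjugate to
\[
\diag\big(\chi(c)^{1/2}e^u,\chi(c)^{-1/2}e^{-u}\big)\oplus0+o(1).
\]
The two diagonal entries are always distinct. By Lemma \ref{lem:cross}, $e^{i\theta_c}\in\partial_\infty B_k$.
\end{proof}

\begin{prop}\label{prop:surround}
Suppose that $(X,q)$ is generic, that $(\sigma^k)^*\cL\simeq\cL$, and that the $k$-phases lie in no closed half-plane. Then $\partial_\infty B_k=S^1$.
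\end{prop}

\begin{proof}
\emph{A family of matrices.} Let $x_1,x_2,x_3\in(0,1)$ be the distinct numbers of Lemma \ref{lem:model}. Pick $z_0\in Z$ and put $\beta_z=\phi_z\bar\phi_{z_0}$. Choose $z_1$ with $\arg\beta_{z_1}$ largest in $(0,\pi)$, and $z_2$ with $\arg\beta_{z_2}$ smallest in $(-\pi,0)$. If some zero has $\beta_z=-1$, call it $z_3$. Otherwise $-1$ is a positive combination of $\beta_{z_1}$ and $\beta_{z_2}$, and we let $z_3$ be any fourth zero. There are weights $b_1,b_2,b_3\in(0,1)$ with
\begin{equation}\label{eq:weights}
\sum_{i=1}^3b_i\beta_{z_i}\in(-1,0),\qquad\sum_{i=1}^3b_ix_i\Im\beta_{z_i}\neq0 .
\end{equation}
To find them, choose $b_1,b_2$ so that the imaginary parts of the first two terms cancel. The second condition then follows from $x_1\neq x_2$. In the first case, take $b_3$ large. In the second, take $b_3$ small and adjust $b_1,b_2$ slightly. Finally scale all the weights down.

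Write $b_i=a_0a_i$ with $a_0,\dots,a_3\in(0,1)$. Let $M(u)$ be the product of the matrix $\mathsf U(a_0\bar\phi_{z_0})$, placed at time $0$, and the matrices $\mathsf L(a_i\phi_{z_i})$, placed at times $x_i$. Each time interval of length $x$ between them, up to time $1$, contributes $\diag(e^{ux},e^{-ux})$. Then
\[
\tr M(u)=2\cosh u+\sum_{i=1}^3b_i\beta_{z_i}e^{u(2x_i-1)} .
\]
By \eqref{eq:weights}, the trace crosses the interval $(1,2)$ transversally at $u=0$. So Lemma \ref{lem:cross} applies on some interval $[-u_0,u_0]$ and provides $\epsilon_1>0$.

\smallskip
\emph{A sequence of closed geodesics.} Let $s$ be large, to be fixed below. Apply Lemma \ref{lem:model} with $d_i=-s^{-1}\log a_i$, and perturb the differential very slightly so that its zeros are simple. Let $Y$ be the spectral curve, rotated so that a lift of $c$ is vertical. Number its zeros so that the four special ones correspond to $z_0,\dots,z_3\in Z$. We rescale $Y$, and $s$ inversely, so that $Y$ has the area of $\Sigma$. The products $sd_i$ and $sd_*$ do not change.

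Let $I$ be an open interval. Since $(X,q)$ is generic, there are $T_j\to\infty$ and $\omega_j\in I$ with $Y_j=g_{T_j}r_{\omega_j}\Sigma\to Y$. The lift of $c$ persists as a closed geodesic $c_j$ of $Y_j$. After changing $\omega_j$ by $o(e^{-2T_j})$, we may assume that $c_j$ is vertical, and still $Y_j\to Y$.

Consider the perpendiculars from $c_j$ to the zeros, on $Y_j$. For large $j$, four of them have lengths and feet as close as we like to those of the model. All the others have length at least $d_*/2$. They lie on the $2(n+1)|Z|$ horizontal separatrices. Along a separatrix, consecutive crossings with $c_j$ are separated by at least the height of the cylinder of $c_j$, which exceeds $d_0/2$. So the lengths $d$ of the other perpendiculars satisfy
\begin{equation}\label{eq:tail}
\sum e^{-sd/2}\leq 2(n+1)|Z|\,\frac{e^{-sd_*/4}}{1-a_0^{1/4}} .
\end{equation}

\smallskip
\emph{Their holonomy.} On $\Sigma$, the geodesic $c_j$ has length comparable to $e^{T_j}$. Its perpendiculars are those of $Y_j$, with lengths multiplied by $e^{-T_j}$, and their feet divide $c_j$ in the same proportions. The passages of the projected geodesic correspond to the perpendiculars shorter than $\delta$.

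Define $\tau$ by $2\tau\sin(\pi/n)=se^{T_j}$, and let $u$ in \eqref{eq:u} range over $[-u_0,u_0]$. Then $\vartheta\to0$ as $j\to\infty$. Cut the closed geodesic into steps, starting with the passage at $z_0$. By Lemma \ref{lem:matrices}, a passage whose perpendicular has length $d$ on $Y_j$ contributes a unipotent matrix with off-diagonal entry of modulus $e^{-sd\cos\vartheta}$. Normalize the reduced matrices to have determinant one. The diagonal factors and the four special passages then reproduce $M(u)$, up to an error that we can make as small as we like. By \eqref{eq:tail}, the other passages change the product by less than $\epsilon_1/3$, once $s$ is fixed large enough. All partial products are bounded.

There are $O(\tau)$ steps, so the errors in \eqref{eq:step} add up to $O(\tau e^{-\epsilon\tau})$. For large $j$, Lemma \ref{lem:cross} gives $t_j\in B_k$ with $|t_j|\to\infty$ and $\arg t_j=\theta_{c_j}+o(1)$. The angle $\theta_{c_j}$ differs from $\omega_j$ by a constant. Since $I$ is arbitrary, $\partial_\infty B_k$ is dense in $S^1$.
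\end{proof}

\subsection{Proof of the remaining theorems}

\begin{proof}[Proof of Theorem \ref{B}]
The first statement combines Propositions \ref{prop:noninv} and \ref{prop:surround}. Theorem \ref{A} shows that (i) implies (ii), and (ii) clearly implies (iii). Assume (iii), so that $\partial_\infty B_k\neq S^1$ and the $k$-phases lie in a closed half-plane. If $n/\gcd(n,k)$ is odd, no two of them are opposite, by Lemma \ref{lem:phases}(i). So they lie in an open half-plane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The first two statements follow from Theorems \ref{A} and \ref{B} and Lemma \ref{lem:phases}(ii). For odd $n$, any two $n$-th roots of unity lie in an open half-plane, which gives (i).

For (ii), fix $j_0\in J$. Divide $(\R/\Z)^{|J|-1}$ into half-open cubes of side $1/4$. Two of the $n$ points $(l(j-j_0)/n)_{j\in J\setminus\{j_0\}}$, $0\leq l<n$, lie in the same cube. The difference $k$ of their indices satisfies $\Re\zeta^{(j-j_0)k}>0$ for all $j\in J$.
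\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
In $\SL(3,\C)$, being Anosov is the same as being $1$-Anosov. The restricted minimal Slodowy slice consists of the cyclic bundles in which one arrow is an isomorphism \cite[Section 2.4]{BDL26}. It is preserved by scaling the Higgs field, so the first main theorem of \cite{BDL26} shows that (iii) implies (i). Clearly (i) implies (ii).

Assume (ii). By Theorem \ref{B} and Lemma \ref{lem:phases}, the bundle is cyclic and the points $\zeta^j$, $j\in J$, lie in an open half-plane. Hence $J\neq\Z/3$, which is (iii).
\end{proof}

\appendix

\section{A flat surface}\label{app}

A \emph{perpendicular} from a regular closed geodesic $c$ to a zero is a segment which leaves $c$ orthogonally, ends at the zero, and contains no other zero.

\begin{lem}\label{lem:model}
Let $g\geq2$ and $n\geq3$. There are $d_*>0$ and distinct numbers $x_1,x_2,x_3\in(0,1)$ with the following property. For all $d_0,\dots,d_3\in(0,d_*/4)$, some Riemann surface of genus $g$ carries a holomorphic $n$-differential with four distinct simple zeros $z_0,\dots,z_3$ and an oriented, simple, non-separating regular closed geodesic $c$, such that:
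\begin{enumerate}
\item[(i)] there are exactly four perpendiculars of length at most $d_*$ from $c$ to the zeros, one to each $z_i$, of length $d_i$;
\item[(ii)] the perpendicular to $z_0$ lies on the left of $c$, and the other three lie on the right;
\item[(iii)] the arc of $c$ from the foot for $z_0$ to the foot for $z_i$ is the fraction $x_i$ of $c$;
\item[(iv)] the balls $B(z_i,d_*)$ are embedded cones.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a small $H>0$. Start with the torus $\R^2/(5\Z\times H\Z)$ and the horizontal circle $c$ through the origin, oriented by the first coordinate. For $d_i$ much smaller than $H$, put
\[
z_1=(-1,-d_1),\quad z_2=(1,-d_2),\quad z_3=(-2,-d_3),\quad z_0=(2,-H+d_0).
\]
The planar segments $[z_1,z_2]$ and $[z_3,z_0]$ are disjoint from each other and from $c$, and the second passes below the first. Slit the torus along both.

For each slit, take two isosceles triangles with the slit as base and with base angles $\pi/n$. Glue them to each other along their equal sides, and glue their bases to the two lips of the slit. Each $z_i$ now has cone angle $2\pi+2\pi/n$. There are two new cone points, the apexes, of angle $2\pi-4\pi/n>0$.

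Develop into the plane the region between the slits, together with the two adjacent triangles. The apexes land near $(0,\tan(\pi/n))$ and $(0,-2\tan(\pi/n))$. The segment between them crosses both bases near their midpoints. It defines an embedded geodesic arc joining the apexes and disjoint from $c$. Slit the surface along this arc. Slit a translation surface of genus $g-1$ along an embedded segment of the same length, at a definite distance from its zeros, and glue the two surfaces crosswise.

The result has genus $g$, and each apex now has angle $2\pi+2\pi(n-2)/n$. All cone angles are at least $2\pi$, and the rotational holonomy consists of $n$-th roots of unity. So the metric is $|q|^{2/n}$ for a holomorphic $n$-differential $q$, with simple zeros at the $z_i$. The curve $c$ is untouched and does not separate.

As the $d_i$ tend to $0$, the construction converges to a flat surface on which $c$ is embedded, passes once through each $z_i$, and avoids the other zeros. So there is $d_*>0$, independent of the $d_i$, such that the other zeros are farther than $d_*$ from $c$, and each $B(z_i,d_*)$ is an embedded cone meeting $c$ in a single chord. This gives (i), (ii) and (iv). Property (iii) holds with $(x_1,x_2,x_3)=(2/5,4/5,1/5)$.
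\end{proof}

The rotational holonomy along $c$ is trivial. So $c$ persists when $q$ is perturbed to have simple zeros, and its lifts to the spectral curve are closed. Under a small enough perturbation, the lengths and feet of the four perpendiculars change as little as we like, and every other perpendicular remains longer than $3d_*/4$.

\begin{thebibliography}{OSWW20}

\bibitem[ACGH85]{ACGH85} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, I}, Springer, 1985.

\bibitem[AGV88]{AGV88} V.~Arnold, S.~Gusein-Zade and A.~Varchenko, \emph{Singularities of differentiable maps, II}, Birkh\"auser, 1988.

\bibitem[BNR89]{BNR89} A.~Beauville, M.~S.~Narasimhan and S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[BPS19]{BPS19} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

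\bibitem[BD25]{BD25} S.~Bronstein and C.~Davalo, \emph{Anosov deformations of Barbot representations}, preprint, 2025.

\bibitem[BDL26]{BDL26} S.~Bronstein, C.~Davalo and Q.~Li, \emph{Anosov representations from cyclic Higgs bundles}, arXiv:2611.14302.

\bibitem[BILW05]{BILW05} M.~Burger, A.~Iozzi, F.~Labourie and A.~Wienhard, \emph{Maximal representations of surface groups: symplectic Anosov structures}, Pure Appl. Math. Q. 1 (2005).

\bibitem[CL17]{CL17} B.~Collier and Q.~Li, \emph{Asymptotics of Higgs bundles in the Hitchin component}, Adv. Math. 307 (2017).

\bibitem[DW15]{DW15} D.~Dumas and M.~Wolf, \emph{Polynomial cubic differentials and convex polygons in the projective plane}, Geom. Funct. Anal. 25 (2015).

\bibitem[EH70]{EH70} C.~Earle and R.~Hamilton, \emph{A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16 (1970).

\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).

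\bibitem[Fil21]{Fil21} S.~Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents}, arXiv:2110.07533.

\bibitem[GMN13]{GMN13} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[Hit87]{Hit87} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[KLP17]{KLP17} M.~Kapovich, B.~Leeb and J.~Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).

\bibitem[Lab06]{Lab06} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[LTW22]{LTW22} J.~Loftin, A.~Tamburelli and M.~Wolf, \emph{Limits of cubic differentials and buildings}, arXiv:2208.07532.

\bibitem[Ma26]{Ma26} W.~Ma, \emph{Holonomy asymptotics along quartic differential rays}, arXiv:2608.04729.

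\bibitem[MS23]{MS23} T.~Mochizuki and S.~Szab\'o, \emph{Asymptotic behaviour of large-scale solutions of Hitchin's equations in higher rank}, arXiv:2303.04913.

\bibitem[OSWW20]{OSWW20} A.~Ott, J.~Swoboda, R.~Wentworth and M.~Wolf, \emph{Higgs bundles, harmonic maps, and pleated surfaces}, arXiv:2004.06071.

\bibitem[PS26]{PS26} B.~Pozzetti and J.~Shi, \emph{Finsler metrics on $1/n$-translation structures on surfaces}, arXiv:2604.02243.

\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem[VV01]{VV01} E.~B.~Van Vleck, \emph{On the convergence of continued fractions with complex elements}, Trans. Amer. Math. Soc. 2 (1901).

\bibitem[YZ26]{YZ26} Z.~Yao and J.~Zhang, \emph{Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\R$}, arXiv:2609.12809.

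\bibitem[Zha25]{Zha25} J.~Zhang, \emph{Non-maximal Anosov representations from surface groups to $\SO_0(2,3)$}, 2025.

\end{thebibliography}
\end{document}
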